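\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{thm-restate}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref,cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\pE}{\widetilde{\mathbb E}}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\bias}{\operatorname{bias}}
\newcommand{\ml}{\operatorname{ml}}
\newcommand{\kcut}{\ensuremath{k}\textsc{-Cut}}

\begin{document}

\title{Sum-of-Squares Lower Bounds for Minimum $k$-cut\\ and Small-Set Expansion}
\author{Claude}
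\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The \kcut{} problem asks for the fewest edges whose removal splits a graph into $k$ pieces. When $k$ is part of the input, no polynomial-time algorithm is known to achieve a constant approximation ratio below $2$. The evidence that $2$ is optimal rests on the Small-Set Expansion Hypothesis, and it has been unclear whether a constant level of the sum-of-squares hierarchy refutes that hypothesis.

We prove that no constant level does. For every $\eta>0$ there is a $\de>0$ such that, for every degree $d$, some graph has expansion at least $1-\eta$ on all sets of measure at most $\de$, while the degree-$d$ relaxation admits a solution of measure exactly $\de$ and expansion at most $\eta$. As a consequence, every constant level of the hierarchy has integrality gap arbitrarily close to $2$ for \kcut, even on simple graphs. Both results are unconditional.
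\end{abstract}

\section{Introduction}

An instance of \kcut{} consists of a graph and an integer $k$. The task is to partition the vertices into $k$ nonempty parts with as few edges between parts as possible.

For constant $k$ the problem is solvable in polynomial time~\cite{GH94}, and a long line of work has reduced the exponent. Li~\cite{Li19} reached $n^{(1+o(1))k}$ on simple graphs, and Gupta, Harris, Lee and Li~\cite{GHLL22} reached the same bound with weights. On simple graphs, matrix multiplication has since lowered the exponent to about $6k/7$~\cite{HL22,LV26}. A reduction from clique suggests that an exponent linear in $k$ is necessary~\cite{Li19}. For large $k$ one therefore turns to approximation.

Here much less has changed. Saran and Vazirani~\cite{SV95} gave a $2$-approximation, and no smaller constant has been achieved since. Manurangsi~\cite{Man17} showed that $2$ is optimal under the Small-Set Expansion Hypothesis of Raghavendra and Steurer~\cite{RS10}. This hypothesis says that for every $\eta>0$ there is a $\de>0$ for which it is NP-hard to tell whether some set of measure $\de$ has expansion at most $\eta$, or all such sets have expansion at least $1-\eta$.

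The natural candidate for refuting the hypothesis, and for beating the factor $2$, is the sum-of-squares (SoS) hierarchy of semidefinite programs. The standard instances that fool weaker relaxations are built from the noisy cube and the short code~\cite{KV15,BGHMRS15}, and constant-degree SoS proves that their small sets expand~\cite{BBHKSZ12,OZ13}. To our knowledge, it was open whether some fixed degree succeeds on every graph.

In this paper we show that no fixed degree does. The relaxations in the two theorems below are defined in \Cref{sec:prelim}.

\begin{theorem}[Main Result]\label{thm:main}
For every $\gamma>0$ and every $d$, there are a simple graph $G$ and an integer $k$ such that the minimum $k$-cut of $G$ is positive and is at least $2-\gamma$ times the value of the degree-$d$ SoS relaxation.
\end{theorem}

\begin{theorem}[Small-Set Expansion]\label{thm:sse}
For every $\eta>0$ there is a $\de>0$ such that, for every $d$, some regular weighted graph has the following two properties.
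\begin{enumerate}
\item Every nonempty set of measure at most $\de$ has expansion at least $1-\eta$.
\item Some degree-$d$ pseudo-expectation satisfies the constraint $\mu(x)=\de$ and has $\pE[\cut(x)]\le\eta\de$.
\end{enumerate}
\end{theorem}

The measure $\de$ does not depend on $d$, so \Cref{thm:sse} has the same order of quantifiers as the hypothesis. These theorems are integrality gaps. They do not prove NP-hardness, and the hypothesis itself remains open. The degree that we fool is unbounded, but it grows very slowly with the size of the graph.

\subsection{Our Techniques}

Our graph is a symmetrized power of a quotient of the noisy cube. Both operations are familiar. What is new is a range of parameters in which they destroy all sparse cuts for a reason that SoS cannot see.

\paragraph{Quotients of the Cube}
Consider the cube $\F_2^K$ in which a step flips each bit with probability about $\e/P$. A subcube that fixes $P$ coordinates is very small and has expansion about $\e$. Following Khot and Naor~\cite{KN06}, we divide the cube by the dual of a linear code $C$, so that the surviving Fourier characters are the codewords. We take a random code of distance at least $t$, where $P/t$ is a constant. Any $P$ coordinates then support only a constant number of codewords, so the small subcubes disappear.

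\paragraph{Pseudo-subcubes}
A moment of order $s$ of a subcube involves only $s$ characters. These form a random tuple of vectors that sum to zero and live on the fixed coordinates. If $P/t$ is exponentially large in $s$, then $C$ contains many tuples with the same pattern of overlaps. We use them to define the moments of a subcube that does not exist, in the spirit of the moments used for planted clique~\cite{FK03,BHKKMP19}.

Positivity has a short explanation. Split a tuple into two halves. Each half has private coordinates, and these have enough entropy to satisfy all of its parity checks. The two halves are therefore nearly independent given the coordinates they share, and the moment matrix is close to a Gram matrix.

\paragraph{Counting Triangles}
To rule out true sparse cuts, we bound the weighted number of triples of light codewords that sum to zero. Hypercontractivity of the cube gives a bound of $2^{O(P)}$, and SoS can prove that bound. We prove a bound that depends only on $P/t$.

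\paragraph{Symmetrization}
The quotient still has sparse cuts of measure $2^{-O(P/t)}$, which would force $\de$ to depend on the degree. To remove them we pass to unordered $R$-tuples of vertices, as in the reduction of Raghavendra, Steurer and Tulsiani~\cite{RST12}. A set of measure much larger than $1/R$ meets almost every tuple and becomes useless. The pseudo-subcube is far smaller, and the tuples that meet it still form a sparse pseudo-cut.

The difficulty is that ``the tuple meets the set'' is an OR of $R$ variables, and $R$ is much larger than the degree we can afford. We replace the OR by a sum, and show that no bounded polynomial of low degree notices the difference. A minimax argument then repairs all errors by adding a small multiple of a true distribution. A repair of this general kind was used for weaker hierarchies in~\cite{RS09}.

\subsection{Related Work}

\paragraph{Approximation algorithms.}
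The spanning-tree linear program for \kcut{} has integrality gap $2-o(1)$~\cite{NR01,CQX20}. There are approximation schemes for planar and minor-free graphs~\cite{BFH19}, and for general graphs in time $(k/\e)^{O(k)}n^{O(1)}$~\cite{LSS20}. Small-set expansion has a subexponential algorithm~\cite{ABS15}. Further uses of SoS for this problem and for unique games appear in~\cite{BKS14,BBKSS21}.

\paragraph{Integrality gaps.}
SoS lower bounds are known for densest $k$-subgraph~\cite{BCGVZ12}, balanced separator~\cite{GSZ14} and the $2\to4$ norm of a general matrix~\cite{HNW19}. None of them yields a small pseudo-set that keeps almost all of its edges in a graph where true small sets keep almost none. That is the regime required for the factor $2$.

\section{Preliminaries}\label{sec:prelim}

A \emph{regular weighted graph} on $\Omega$ is a symmetric nonnegative matrix $A$ whose rows sum to $1$. We write $u\sim v$ when $u$ is uniform and $v$ is drawn from $A(u,\cdot)$. Norms and inner products of functions on vertices use the uniform probability measure. For $x\in\R^\Omega$, put
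\[ \mu(x)=\E_v\,x_v,\qquad \cut(x)=\E_{u\sim v}\,x_u(1-x_v)=\mu(x)-\langle x,Ax\rangle . \]
A set with indicator vector $x$ has \emph{measure} $\mu(x)$ and \emph{expansion} $\cut(x)/\mu(x)$.

\paragraph{Sum of Squares.}
We identify functions of Boolean variables with multilinear polynomials. A \emph{degree-$2d$ pseudo-expectation} is a linear functional $\pE$ on functions of degree at most $2d$, with $\pE[1]=1$ and $\pE[q^2]\ge0$ whenever $\deg q\le d$. It satisfies the constraint $p=0$ if $\pE[pq]=0$, and the constraint $p\ge0$ if $\pE[pq^2]\ge0$, for all $q$ for which the degrees add up to at most $2d$. The SoS relaxation of a program optimizes over pseudo-expectations that satisfy its constraints. For \kcut{} we use Boolean variables $y_{w,i}$, indicating that vertex $w$ lies in part $i$, and the program
\begin{equation}\label{eq:program}
\min\sum_{ww'\in E(G)}\Big(1-\sum_{i=1}^k y_{w,i}\,y_{w',i}\Big)
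\quad\text{subject to}\quad \sum_{i}y_{w,i}=1\ \ \forall w,\qquad \sum_w y_{w,i}\ge1\ \ \forall i .
\end{equation}

\begin{fact}\label{fact:local}
On functions of any fixed $d$ variables, a degree-$2d$ pseudo-expectation agrees with a probability distribution.
\end{fact}

\begin{fact}\label{fact:sub}
Let $\pE$ have degree $2dm$, and let $y(x)$ be a vector of Boolean functions of degree at most $m$. Then $q\mapsto\pE[q(y(x))]$ is a degree-$2d$ pseudo-expectation. It satisfies every equation that holds at $y(x)$ for all Boolean $x$.
\end{fact}

The first fact holds because the indicator of an assignment is its own square. The second is immediate from the definition.

\paragraph{Codes.}
We identify $a\in\F_2^K$ with its support and write $|a|$ for its weight. The support $\supp W$ of a subspace is the union of the supports of its elements. Vectors $h_1,\ldots,h_K\in\F_2^c$ define the \emph{syndrome} $h(a)=\sum_{i\in a}h_i$ and the code $C=\ker h$. We write $h^\top z=(\langle z,h_i\rangle)_{i\in[K]}$; these vectors form $C^\perp$. The characters of the group $V=\F_2^K/C^\perp$ are $\chi_a(y)=(-1)^{\langle a,y\rangle}$ for $a\in C$. Functions on $C$ or $C^R$ are measured in the counting norm $\|\cdot\|_2$. For $y\in\F_2^K$ put $\bias(y)=\frac1K\sum_i(-1)^{y_i}$.

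\begin{definition}[$(t,J)$-code]\label{def:code}
We call $C$ a $(t,J)$-code if $2^c=K^{2t}$ and
\begin{enumerate}
\item every subspace $W\subseteq C$ with $|\supp W|\le J$ satisfies $|\supp W|\ge t\dim W$;
\item $|\bias(h^\top z)|\le K^{-1/3}$ for every nonzero $z\in\F_2^c$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:code}
For all positive integers $t,J$, a $(t,J)$-code exists whenever $K$ is a large enough power of two.
\end{lemma}
\begin{proof}
Choose the $h_i$ uniformly and independently. Fix $u\le J$ and $j$ with $u/t<j\le u$. At most $K^u2^{uj}$ subspaces have dimension $j$ and support size $u$. Each lies in $C$ with probability $2^{-cj}\le K^{-2u}$. Hence the first property fails with probability tending to $0$ as $K$ grows. By Hoeffding's inequality, the second fails with probability at most $2K^{2t}e^{-K^{1/3}/2}$.
\end{proof}

We use two classical theorems. An \emph{information set} of a code is a set of coordinates $I$ such that restriction to $I$ is a bijection from the code to $\F_2^I$.

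\begin{theorem}[Bonami; see {\cite[Theorem 9.21]{OD14}}]\label{thm:bonami}
A polynomial $g$ of degree at most $\ell$ in independent uniform signs satisfies $\|g\|_4\le3^{\ell/2}\|g\|_2$.
\end{theorem}

\begin{theorem}[Edmonds' base packing theorem~\cite{Edm65}, stated for codes]\label{thm:edmonds}
If every subspace $W$ of a linear code satisfies $|\supp W|\ge t\dim W$, then the code has $t$ pairwise disjoint information sets.
\end{theorem}

Edmonds' condition is that $|\overline X|\ge t\,(\operatorname{rank}-\operatorname{rank}(X))$ for every set $X$ of columns of a generator matrix. It follows by taking $W$ to be the subcode that vanishes on $X$.

\section{Construction Outline}

This section defines the graph and derives \Cref{thm:sse} from two technical results, which are proved in \Cref{sec:pseudo,sec:triangles}. The graph has parameters $\e\in(0,1)$, positive integers $d,R,t$, and a code $C$. Set
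\[ P=2\cdot4^dt,\qquad V=\F_2^K/C^\perp,\qquad \Omega=V^R . \]
The weight $A(u,v)$ is the probability that the following procedure returns $v$ on input $u$.

\begin{algorithm}[H]
\caption{\texttt{Step}$(u_1,\ldots,u_R)$}
\begin{algorithmic}[1]
\For{each $i\in[R]$ independently}
\State With probability $1-e^{-\e}$, let $v_i$ be a uniform element of $V$.
\State Otherwise, obtain $v_i$ from $u_i$ by flipping each bit independently with probability $(1-e^{-\e/P})/2$.
\EndFor
\State \Return $(v_1,\ldots,v_R)$ in uniformly random order
\end{algorithmic}
\end{algorithm}

Thus $A=\Pi T_\e$, where $T_\e$ performs the loop and $\Pi$ is the orthogonal projection onto symmetric functions. These operators commute. The character of $\Omega$ indexed by $\mathbf a=(a_1,\ldots,a_R)\in C^R$ is an eigenfunction of $T_\e$ with eigenvalue $e^{-\e\cost(\mathbf a)}$, where
\[ \cost(\mathbf a)=\sum_{i:\,a_i\ne0}\big(1+|a_i|/P\big). \]

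\begin{restatable}{theorem}{pseudo}\label{thm:pseudo}
Fix $\e,\de\in(0,1)$, $d\ge2$ and $R\ge1$. Let $t\to\infty$, let $K$ be large enough in terms of $t$, and let $C$ be a $(t,J)$-code of length $K$ for some $J$. Then there is a degree-$2d$ pseudo-expectation over $x\in\{0,1\}^\Omega$ with
\[ \pE[(\mu(x)-\de)^2]=o(1)\qquad\text{and}\qquad\pE[\cut(x)]\le2\e\de+o(1). \]
\end{restatable}

\begin{restatable}{theorem}{triangles}\label{thm:triangles}
For all positive integers $\Gamma,t$ there are $M=M(\Gamma)\ge1$ and $J=J(\Gamma,t)$ with the following property. If $C$ is a $(t,J)$-code and $F_1,F_2,F_3:C\to\R_{\ge0}$ are supported on codewords of weight at most $\Gamma t$, then
\[ \sum_{a_1+a_2+a_3=0}F_1(a_1)F_2(a_2)F_3(a_3)\le M\,\|F_1\|_2\|F_2\|_2\|F_3\|_2 . \]
\end{restatable}

It is essential that $M$ does not depend on $t$. Given $\eta\in(0,1)$ and a target degree $2d_0\ge4$, we choose the parameters in three stages.
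\begin{enumerate}
\item Put $\e=\eta/4$. Choose a positive integer $r$ with $2e^{-\e r/2}\le\eta^2/2$, and put $B=(4r+1)^2(6r)^{4r}$. Let $\de$ be a power of $1/2$ with $B\sqrt\de\le\eta^2/2$, and let $m\ge(2/(\e\de))^2$ be a power of two. All of these depend only on $\eta$.
\item Put $d=md_0$, $\Gamma=4^{d+1}r$ and $R=\lceil M(\Gamma)^2\rceil$. Note that $2rP=\Gamma t$.
\item Take $t$ large. Then take a $(t,J(\Gamma,t))$-code of large length $K$ from \Cref{lem:code}.
\end{enumerate}

\subsection{Soundness}

\begin{lemma}\label{lem:symmetric}
Let $F:C^R\to\R_{\ge0}$ be invariant under permutations of the $R$ coordinates and supported on tuples of cost at most $2r$. Then
\[ \sum_{\mathbf a_1+\mathbf a_2+\mathbf a_3=0}F(\mathbf a_1)F(\mathbf a_2)F(\mathbf a_3)\le B\|F\|_2^3 . \]
\end{lemma}
\begin{proof}
Assume $\|F\|_2=1$ and put $s=2r$. A tuple in the support has at most $s$ nonzero entries, each of weight at most $\Gamma t$. Let $F_I$ be the restriction of $F$ to tuples whose nonzero entries are exactly those in $I\subseteq[R]$. By symmetry,
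\[ \|F_I\|_2^2\le\tbinom R{|I|}^{-1}\le(s/R)^{|I|}\qquad\text{for }|I|\le s. \]

Group the terms by the sets $I_1,I_2,I_3$ of nonzero entries. No index lies in exactly one of these sets. Say that $p$ indices lie in exactly two and $u$ lie in all three, so that $2p+3u\le3s$. We claim that the group contributes at most $M^u\prod_j\|F_{I_j}\|_2$. Use induction on the number of indices. Slice the three functions by the entry at one index and bound the sum for each triple of slices inductively. What remains is a sum of products of slice norms. It costs a factor $M$ by \Cref{thm:triangles} if the index lies in all three sets, and a factor $1$ by Cauchy--Schwarz if it lies in two.

At most $3^pR^{p+u}$ triples $(I_1,I_2,I_3)$ have given values of $p,u$. Since $R\ge M^2$, together they contribute at most
\[ 3^pR^{p+u}M^u(s/R)^{p+3u/2}=(3s)^p\big(s^{3/2}M/\sqrt R\big)^u\le(3s)^{2s}. \]
There are at most $(2s+1)^2$ pairs $(p,u)$.
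\end{proof}

\begin{lemma}[Soundness]\label{lem:sound}
Every $f:\Omega\to[0,1]$ with $\mu(f)\le\de$ satisfies $\langle f,Af\rangle\le\eta\,\mu(f)$.
\end{lemma}
\begin{proof}
Write $\mu=\mu(f)$ and $g=\Pi T_{\e/2}f$. Then $g$ is symmetric, takes values in $[0,1]$, and has mean $\mu$. Moreover $\langle f,Af\rangle=\E g^2\le\mu$.

Let $g_r$ be the part of the Fourier expansion of $g$ with cost at most $r$. Then $\|g-g_r\|_2\le e^{-\e r/2}\sqrt\mu$, and so
\[ \E g^3=\E[g\,g_r^2]+\E[g\,(g-g_r)(g+g_r)]\le\E[g\,g_r^2]+2e^{-\e r/2}\mu . \]
Cost is subadditive, so $\E[g\,g_r^2]$ involves only coefficients of $g$ with cost at most $2r$. Applying \Cref{lem:symmetric} to their absolute values gives $\E[g\,g_r^2]\le B\mu^{3/2}$. By the choice of $r$ and $\de$, we get $\E g^3\le\eta^2\mu$. Finally, Cauchy--Schwarz gives $(\E g^2)^2\le\E g\cdot\E g^3\le\eta^2\mu^2$.
\end{proof}

\subsection{Completeness}

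\Cref{thm:pseudo} controls the measure only approximately. We make it exact by correcting small blocks of vertices separately.

\begin{lemma}[Completeness]\label{lem:complete}
There are a degree-$2d$ pseudo-expectation $\pE$, a partition of $\Omega$ into blocks of size $m$, and Boolean functions $x'_v$ of $x$ such that:
\begin{enumerate}
\item $x'_v$ depends only on the variables in the block of $v$;
\item for every Boolean $x$, the vector $x'$ has exactly $\de m$ ones in each block;
\item $\pE[\cut(x')]\le\eta\de$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $\pE$ from \Cref{thm:pseudo}. Since $|\Omega|$ is a large power of two, it is divisible by $m$. For a block $Q$ put $\Delta_Q=\frac1m\sum_{v\in Q}(x_v-\de)$. If $Q$ is a uniformly random set of size $m$, expanding the square gives
\[ \E_Q\,\pE[\Delta_Q^2]\le\frac1m+2\,\pE[(\mu(x)-\de)^2]=\frac1m+o(1). \]
Fix a partition whose average over blocks satisfies the same bound.

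In each block, obtain $x'$ from $x$ by changing $m|\Delta_Q|$ entries, according to any fixed rule, so that exactly $\de m$ ones remain. By \Cref{fact:local} and Cauchy--Schwarz, $\E_v\,\pE|x'_v-x_v|\le m^{-1/2}+o(1)$. The inequality
\[ x'_u(1-x'_v)\le x_u(1-x_v)+|x'_u-x_u|+|x'_v-x_v| \]
involves at most $2m\le d$ variables, so it also holds under $\pE$. Therefore
\[ \pE[\cut(x')]\le2\e\de+2m^{-1/2}+o(1)\le3\e\de+o(1)\le\eta\de \]
for large $t$.
\end{proof}

\Cref{lem:sound} gives the first property in \Cref{thm:sse}. \Cref{lem:complete} and \Cref{fact:sub} give the second, with degree $2d_0$. The deduction of \Cref{thm:main} is in \Cref{sec:kcut}.

\section{The Pseudo-expectation}\label{sec:pseudo}

We now prove the first technical result.

\pseudo*

Throughout this section, $o(1)$ denotes a quantity that tends to $0$ as $t\to\infty$, at a rate depending only on $\e,\de,d,R$. We first construct random tuples of codewords. From them we build a linear functional that is nearly positive and nearly Boolean, and then we turn it into a pseudo-expectation.

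\subsection{Random Frames}

Call $y\in V$ \emph{far} if all of its representatives in $\F_2^K$ have bias at most $K^{-1/3}$ in absolute value. By Hoeffding's inequality, the fraction of elements that are not far is at most $2K^{2t}e^{-K^{1/3}/2}=o(1)$. Put $\theta=K^{-t/3}$.

\begin{lemma}\label{lem:class}
Let $\xi\in\F_2^K$ be the sum of $\ell\ge7t$ independent uniformly random unit vectors, and let $s\in\F_2^c$. Then $\Pr[h(\xi)=s]=(1\pm\theta)2^{-c}$. If $y$ represents a far element, then $\big|\E[(-1)^{\langle\xi,y\rangle}\mid h(\xi)=s]\big|\le2\theta$.
\end{lemma}
\begin{proof}
For every $y\in\F_2^K$,
\[ \E\big[(-1)^{\langle\xi,y\rangle}\mathbf 1[h(\xi)=s]\big]=2^{-c}\sum_{z\in\F_2^c}(-1)^{\langle z,s\rangle}\bias(y+h^\top z)^\ell . \]
Note that $K^{-7t/3}=\theta2^{-c}$. For $y=0$, the term $z=0$ contributes $2^{-c}$, and the others contribute at most $\theta2^{-c}$ in total by \Cref{def:code}. For far $y$, the entire expression is at most $\theta2^{-c}$ in absolute value.
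\end{proof}

\begin{definition}[Frame]\label{def:frame}
Let $D=2d-1$. A random \emph{frame} $(b_1,\ldots,b_D)\in C^D$ is drawn as follows.
\begin{enumerate}
\item For each nonzero $z\in\F_2^D$, create $N_z$ \emph{tokens} with \emph{label} $z$. The $N_z$ are independent Poisson variables of mean $8t$. The labelled tokens form the \emph{pattern}, which is \emph{good} if $N_z\ge7t$ for all $z$. If the pattern is not good, set all $b_j=0$.
\item Otherwise, give each token a \emph{position} in $[K]$, and let $b_j$ be the sum of the unit vectors at the positions of the tokens with $z_j=1$. The positions are chosen uniformly subject to $b_1,\ldots,b_D\in C$.
\end{enumerate}
\end{definition}

By Chebyshev's inequality, the pattern is good with probability at least $1-2^D\cdot8/t=1-o(1)$. The conditioning in the second step is well defined. Indeed, fix the positions of all tokens whose labels are not unit vectors. The tokens labelled by the $j$th unit vector affect only $b_j$. Thus, by \Cref{lem:class}, independent uniform positions satisfy the condition with probability
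\begin{equation}\label{eq:valid}
(1\pm\theta)^D\,2^{-cD}.
\end{equation}

\begin{lemma}\label{lem:frame}
A random frame has the following properties.
\begin{enumerate}
\item Its distribution is invariant under invertible linear substitutions of $b_1,\ldots,b_D$.
\item $\E|b_1|\le P$.
\item $\E\max_{y\text{ far}}\big|\E[\chi_{b_D}(y)\mid b_1,\ldots,b_{D-1}]\big|=o(1)$.
\item Let $U=(b_1,b_2,\ldots,b_d)$ and $U'=(b_1,b_{d+1},\ldots,b_{2d-1})$. The pair $(U,U')$ is within total variation distance $o(1)$ of a pair that is independent and identically distributed conditioned on some random variable $Z$.
\end{enumerate}
\end{lemma}
\begin{proof}
An invertible substitution permutes the nonzero labels, and it preserves both goodness and the condition on the positions. This proves the first property. The second holds because the expected number of tokens with $z_1=1$ is $2^{D-1}\cdot8t=P$.

For the third, reveal the pattern and the positions of all tokens except those labelled by the last unit vector. This determines $b_1,\ldots,b_{D-1}$. If the pattern is good, then $b_D$ is a fixed vector plus a sum $\xi$ as in \Cref{lem:class}, conditioned on its syndrome. The maximum is then at most $2\theta$. By Jensen's inequality, revealing less cannot increase the expected maximum.

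For the fourth, write a label as $(z_1,z',z'')$ with $z',z''\in\F_2^{d-1}$. Call a token \emph{central} if $z_1=1$. Call any other token \emph{left} if $z''=0$, \emph{right} if $z'=0$, and \emph{shared} otherwise. The \emph{left data} consist of the labels $z'$ of the central and shared tokens, together with the numbers of left tokens of each label. The \emph{right data} are defined symmetrically.

Condition on the numbers of central and shared tokens. The two labels $z',z''$ of a central token are independent and uniform. Those of a shared token are independent and uniform among nonzero vectors. The counts of left and right tokens are independent Poisson variables. Hence the left and right data are independent and identically distributed.

Now consider a second experiment. Draw the numbers of central and shared tokens, and give these tokens uniform positions subject only to $b_1\in C$. Let $Z$ be the outcome. Then do the following twice, independently: draw the data of one side, and give that side's own tokens uniform positions subject to its $d-1$ new vectors lying in $C$. A side outputs the all-zero tuple instead if there are fewer than $7t$ central tokens, or fewer than $7t$ of its own tokens with some label. The two outputs are independent and identically distributed given $Z$.

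The pattern has the same distribution in both experiments. Fix a good pattern. In both experiments the positions are supported on the event $b_1,\ldots,b_D\in C$. Their density with respect to uniform positions is $(1\pm\theta)^{-D}2^{cD}$ on that event. For the frame this is \eqref{eq:valid}. For the second experiment, apply the same argument once to $b_1$ and once to each side. The total variation distance is therefore $o(1)$.
\end{proof}

For $1\le s\le2d$, a \emph{zero-sum $s$-tuple} is a random tuple distributed as
\[ (a_1,\ldots,a_s)=(b_1,\ldots,b_{s-1},\ b_1+\cdots+b_{s-1}). \]
For $s=1$ this means $a_1=0$. By the first property in \Cref{lem:frame}, any $s$ formal linear combinations of the frame whose only linear relation is that they sum to zero have this distribution. In particular, a zero-sum tuple is exchangeable, and summing its entries over the classes of a partition of $[s]$ gives another zero-sum tuple.

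\subsection{An Approximate Solution}

Call $v\in\Omega$ \emph{generic} if $v_i-v_{i'}$ is far for all $i\ne i'$. All but an $o(1)$ fraction of the vertices are generic. For $a\in C$, define $X_a\in[-R,R]^\Omega$ by
\[ X_a(v)=\sum_{i=1}^R\chi_a(v_i)\quad\text{if $v$ is generic},\qquad X_a(v)=0\quad\text{otherwise}. \]

In this subsection polynomials are formal, so $x_v^2$ and $x_v$ are different. We write $\ml(p)$ for the result of replacing every positive power of each $x_v$ by $x_v$. On polynomials of degree at most $2d$ with no constant term, define a linear functional $\Lambda$ by
\begin{equation}\label{eq:Lambda}
\Lambda(x_{v_1}\cdots x_{v_s})=\frac1R\,\E\prod_{j=1}^sX_{a_j}(v_j),
\end{equation}
where $(a_1,\ldots,a_s)$ is a zero-sum tuple and the $v_j$ may repeat. Exchangeability makes this well defined. For any $s$-linear form $p_s$, we have $\Lambda(p_s(x,\ldots,x))=\frac1R\E\,p_s(X_{a_1},\ldots,X_{a_s})$.

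One should think of $\Lambda$ as the expectation over a random set of negligible measure, divided by that measure. We need the following standard polarization bound.

\begin{lemma}\label{lem:polar}
Let $p$ be a polynomial of degree at most $2d$ with values in a Euclidean space, and suppose that $\|p\|\le1$ on $[0,1]^\Omega$. Let $p_s$ be the symmetric $s$-linear form of its degree-$s$ part. Then $\|p_s(z_1,\ldots,z_s)\|\le c_d\prod_j\|z_j\|_\infty$, where $c_d$ depends only on $d$.
\end{lemma}
\begin{proof}
By taking inner products with unit vectors, we may assume that $p$ is real-valued. If all $z_j\in[0,1]^\Omega$, then $\alpha\mapsto p(\sum_j\alpha_jz_j)$ is a polynomial of degree at most $2d$ that is bounded by $1$ on $[0,1/s]^s$. Its coefficients are therefore bounded in terms of $d$. The coefficient of $\alpha_1\cdots\alpha_s$ is $s!\,p_s(z_1,\ldots,z_s)$. For general $z_j$, rescale and split into positive and negative parts.
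\end{proof}

\begin{lemma}[Near-positivity]\label{lem:positive}
Let $q$ be a vector-valued polynomial of degree at most $d$ with $q(0)=0$ and $\|q\|\le1$ on $[0,1]^\Omega$. Then $\Lambda(\|q\|^2)\ge-o(1)$, uniformly in $q$.
\end{lemma}
\begin{proof}
Let $q_1,\ldots,q_d$ be the symmetric forms of $q$, and put
\[ \phi(b_1,\ldots,b_d)=\sum_{s=1}^dq_s\big(X_{b_2},\ldots,X_{b_s},\ X_{b_1+\cdots+b_s}\big). \]
The $s$ codewords in the $s$th summand add up to $b_1$. Take the $s$th summand of $\phi(U)$ and the $s'$th summand of $\phi(U')$. Their $s+s'$ codewords sum to zero, and as formal combinations they span a space of dimension $s+s'-1$. So they form a zero-sum tuple, and
\[ \Lambda(\|q\|^2)=\frac1R\,\E\langle\phi(U),\phi(U')\rangle . \]
By \Cref{lem:polar}, $\|\phi\|\le dc_dR^d$. By the fourth property in \Cref{lem:frame}, the expectation is therefore within $o(1)$ of a quantity of the form $\E_Z\|\E[\phi\mid Z]\|^2\ge0$.
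\end{proof}

\begin{lemma}[Near-Booleanity]\label{lem:boolean}
Let $p$ be a real polynomial of degree at most $2d$ with $p(0)=0$ and $|p|\le1$ on $[0,1]^\Omega$. Then $|\Lambda(p)-\Lambda(\ml(p))|=o(1)$, uniformly in $p$.
\end{lemma}
\begin{proof}
It suffices to treat each symmetric form $p_s$ of $p$. View $p_s$ as an array indexed by $\Omega^s$. For a partition $\pi$ of $[s]$, let $p_\pi$ be the form with one argument for each class $Q\in\pi$, given by
\[ p_\pi\big((z_Q)_{Q\in\pi}\big)=\sum_{(v_Q)_{Q\in\pi}\text{ distinct}}p_s[v]\prod_{Q\in\pi}z_Q(v_Q). \]
Here $v\in\Omega^s$ has the entry $v_Q$ at every index in $Q$.

We first bound $p_\pi$. Drop the word ``distinct'' for a moment. The resulting form is an average of values of $p_s$: in each class $Q$, put independent random sign vectors in all arguments but one, and put their entrywise product times $z_Q$ in the remaining argument. So this form obeys the bound of \Cref{lem:polar}. Inclusion--exclusion over coarser partitions restores distinctness. Hence $|p_\pi((z_Q)_Q)|\le c'_d\prod_Q\|z_Q\|_\infty$ for a constant $c'_d$.

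Let $(a_1,\ldots,a_s)$ be a zero-sum tuple and put $a_Q=\sum_{j\in Q}a_j$. With entrywise products, the contributions of $p_s$ to $R\,\Lambda(p)$ and to $R\,\Lambda(\ml(p))$ are, respectively,
\[ \sum_\pi\E\,p_\pi\Big(\Big(\prod_{j\in Q}X_{a_j}\Big)_{Q\in\pi}\Big)\qquad\text{and}\qquad\sum_\pi\E\,p_\pi\big((X_{a_Q})_{Q\in\pi}\big). \]
We pass from the first to the second by changing one argument $Q$ at a time. The other arguments are bounded in terms of $R$ and $d$, and they are determined by $(a_l)_{l\notin Q}$. It is thus enough to show that
\begin{equation}\label{eq:collision}
\E\,\Big\|\E\Big[\prod_{j\in Q}X_{a_j}-X_{a_Q}\ \Big|\ (a_l)_{l\notin Q}\Big]\Big\|_\infty=o(1).
\end{equation}

The difference vanishes at vertices that are not generic. At a generic vertex $v$, it is the sum of $\prod_{l\in Q}\chi_{a_l}(v_{i_l})$ over all nonconstant maps $l\mapsto i_l$ from $Q$ to $[R]$. Fix such a map, and choose $j,j'\in Q$ with $i_j\ne i_{j'}$. Since the tuple sums to zero, $(a_l)_{l\ne j,j'}$ determines $a_j+a_{j'}$. So the term equals $\chi_{a_j}(v_{i_j}-v_{i_{j'}})$ times a sign determined by $(a_l)_{l\ne j,j'}$ and $v$. The element $v_{i_j}-v_{i_{j'}}$ is far. By Jensen's inequality, this map contributes at most
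\[ \E\max_{y\text{ far}}\big|\E[\chi_{a_j}(y)\mid(a_l)_{l\ne j,j'}]\big| \]
to \eqref{eq:collision}. The entries $(a_l)_{l\ne j'}$ are linearly independent combinations of the frame. Hence the last quantity is $o(1)$ by the first and third properties in \Cref{lem:frame}. There are at most $R^{2d}$ maps.
\end{proof}

We also need the first two moments. Write $\kappa(u,v)=\Lambda(x_ux_v)=\frac1R\E[X_{b_1}(u)X_{b_1}(v)]$, so that $|\kappa|\le R$.

\begin{lemma}\label{lem:moments}
For generic $v$ we have $\Lambda(x_v)=1$. For independent uniform $u,v$ we have $\E_{u,v}|\kappa(u,v)|=o(1)$. Finally, $\E_{u\sim v}\,\kappa(u,v)\ge1-2\e-o(1)$.
\end{lemma}
\begin{proof}
The first statement holds because $X_0(v)=R$. For generic $u,v$ we have $\kappa(u,v)=\frac1R\sum_{i,i'}\E\,\chi_{b_1}(u_i-v_{i'})$. If $u,v$ are independent, all these differences are far with probability $1-o(1)$. In that case each term is $o(1)$ by \Cref{lem:frame}, which proves the second statement.

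For the third, we may replace $X_a$ by $X^+_a(v)=\sum_i\chi_a(v_i)$, defined at all vertices, with an error of $o(1)$. This function is symmetric. It is an eigenfunction of $A$ with a positive eigenvalue that is at least $1-\e(1+|a|/P)$, and $\|X_a^+\|_2^2\ge R$. Now average over $a=b_1$ and use $\E|b_1|\le P$.
\end{proof}

\subsection{An Exact Solution}

From here on, polynomials are again functions on $\{0,1\}^\Omega$, and $\Lambda$ is applied to their multilinear representations.

\begin{lemma}[Repair]\label{lem:repair}
There are $\zeta=o(1)$ and a probability distribution $\nu$ on $\{0,1\}^\Omega$ such that $\Lambda'=\Lambda+\zeta\E_\nu$ satisfies $\Lambda'(q^2)\ge0$ for every $q$ of degree at most $d$ with $q(0)=0$.
\end{lemma}
\begin{proof}
Let $\sigma=\sum_lq_l^2$ be a sum of squares of such functions, and let $q=(q_l)_l$ be multilinear. Its value at a point of $[0,1]^\Omega$ is an average of its values at Boolean points. So the formal polynomial $\|q\|^2$ is bounded on $[0,1]^\Omega$ by the maximum of $\sigma$ on Boolean points. After scaling, \Cref{lem:positive,lem:boolean} give
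\[ \Lambda(\sigma)+\zeta\max_\nu\E_\nu[\sigma]\ge0 \]
for some $\zeta=o(1)$ that does not depend on $\sigma$.

The sums of squares $\sigma$ of uniform mean $1$ form a compact convex set, since they are the image of the positive semidefinite matrices of trace $1$ in an orthonormal basis. The expression $\Lambda(\sigma)+\zeta\E_\nu[\sigma]$ is affine in each of $\sigma$ and $\nu$. By the minimax theorem, a single $\nu$ works for all $\sigma$.
\end{proof}

It remains to raise the measure to $\de$. We imitate the union of a Poisson number of independent samples from $\Lambda'$. Put $\rho=-\ln(1-\de)$. For $S\subseteq\Omega$ with $|S|\le2d$, let $w_S=1-\prod_{v\in S}(1-x_v)$, and define
\begin{equation}\label{eq:union}
\pE\Big[\prod_{v\in S}(1-x_v)\Big]=\exp\big(-\rho\,\Lambda'(w_S)\big).
\end{equation}
The products on the left form a basis of the functions of degree at most $2d$. Taking $S=\emptyset$ gives $\pE[1]=1$.

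\begin{proof}[Proof of \Cref{thm:pseudo}]
We first check positivity. Since $w_{S\cup S'}=w_S+w_{S'}-w_Sw_{S'}$, the moment matrix in our basis has entries
\[ e^{-\rho\Lambda'(w_S)}\cdot e^{\rho\Lambda'(w_Sw_{S'})}\cdot e^{-\rho\Lambda'(w_{S'})}\qquad(|S|,|S'|\le d). \]
The matrix $(\Lambda'(w_Sw_{S'}))_{S,S'}$ is positive semidefinite by \Cref{lem:repair}. By the Schur product theorem, so is the entrywise exponential of any positive multiple of it. Hence $\pE$ is a pseudo-expectation of degree $2d$.

For generic $u,v$ we have $\Lambda'(x_v)=1+o(1)$ and $\Lambda'(x_ux_v)=\kappa(u,v)+o(1)$. When $u=v$, the latter uses \Cref{lem:boolean}. Therefore
\[ \pE[1-x_v]=1-\de+o(1),\qquad\pE[(1-x_u)(1-x_v)]=(1-\de)^2e^{\rho\kappa(u,v)}+o(1). \]
For all other vertices these quantities lie in $[0,1]$ by \Cref{fact:local}, so those vertices change our averages by $o(1)$.

Averaging over independent $u,v$ and using \Cref{lem:moments}, we get $\pE[1-\mu(x)]=1-\de+o(1)$ and $\pE[(1-\mu(x))^2]=(1-\de)^2+o(1)$. Thus $\pE[(\mu(x)-\de)^2]=o(1)$. Finally, for generic $u,v$,
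\[ \pE[x_u(1-x_v)]=(1-\de)\big(1-e^{-\rho(1-\kappa(u,v))}\big)+o(1)\le(1-\de)\rho\,(1-\kappa(u,v))+o(1). \]
Average over $u\sim v$. \Cref{lem:moments} and the inequality $(1-\de)\rho\le\de$ give $\pE[\cut(x)]\le2\e\de+o(1)$.
\end{proof}

\section{Triangles of Light Codewords}\label{sec:triangles}

We now prove the second technical result.

\triangles*

Put
\[ L=\Gamma t,\qquad j=2\Gamma+1,\qquad\beta=2^{-L}8^{-Lj}/L,\qquad J=L/\beta . \]
Only the first property in \Cref{def:code} is used. We begin with functions that involve at most $J$ coordinates, and then reduce the general case to this one.

\subsection{Restricted Case: Few Coordinates}

For $H\subseteq[K]$, let $C_H$ be the set of codewords supported in $H$. Put $M_0=2\cdot9^\Gamma$.

\begin{lemma}\label{lem:few}
Suppose that $|H|\le J$. Let $g:V\to\R$ have its Fourier support on codewords of weight at most $L$ that all agree outside $H$. Then $\|g\|_4\le M_0\|g\|_2$.
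\end{lemma}
\begin{proof}
Multiplying $g$ by one of its characters changes neither norm. So we may assume that its Fourier support lies in $C_H$ and has weight at most $2L$. By \Cref{thm:edmonds}, $C_H$ has disjoint information sets $I_1,\ldots,I_t$.

For a codeword $a$ of weight at most $2L$, let $n(a)$ be the number of indices $l$ with $|a\cap I_l|\le4\Gamma$. Then $n(a)\ge t/2$. Define $g_l$ by
\[ \widehat{g_l}(a)=\widehat g(a)\cdot\frac t{n(a)}\cdot\mathbf 1[\,|a\cap I_l|\le4\Gamma\,]. \]
Then $g$ is the average of the $g_l$, and $\|g_l\|_2\le2\|g\|_2$. Restriction to $I_l$ is a group isomorphism from $C_H$ to $\F_2^{I_l}$. Hence $g_l$ has the same moments as a polynomial of degree at most $4\Gamma$ in independent signs. \Cref{thm:bonami} gives $\|g_l\|_4\le9^\Gamma\|g_l\|_2$, and the triangle inequality finishes the proof.
\end{proof}

\subsection{General Case}

It suffices to treat $F_1=F_2=F_3=F$ with $\|F\|_2=1$, at the cost of a factor $27$ in $M$: normalize the three functions and add them. Then $p(a)=F(a)^2$ is a probability distribution on codewords.

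A triple with $a_1+a_2+a_3=0$ can be written uniquely as
\[ a_1=I_2\cup I_3,\qquad a_2=I_3\cup I_1,\qquad a_3=I_1\cup I_2 \]
with $I_1,I_2,I_3$ disjoint. Since the $a_i$ are codewords, these three pieces have the same syndrome. We call it the \emph{syndrome of the triple}. Define
\[ w(s)=\sum_ap(a)\,\big|\{I\subseteq a:h(I)=s\}\big|,\qquad\text{so that}\qquad\sum_sw(s)\le2^L . \]
Call $s$ \emph{popular} if $w(s)>4^{-L}$. There are at most $8^L$ popular syndromes.

\begin{claim}\label{clm:unpopular}
Triples whose syndrome is not popular contribute at most $1$.
\end{claim}
\begin{proof}
For sets $I,I'$ of syndrome $s$, let $N_s(I,I')=F(I\cup I')$ if they are disjoint, and $N_s(I,I')=0$ otherwise. The squared Frobenius norm of $N_s$ is $w(s)$. Triples of syndrome $s$ contribute $\operatorname{Tr}(N_s^3)\le w(s)^{3/2}$. If $s$ is not popular, this is at most $2^{-L}w(s)$. Now sum over $s$.
\end{proof}

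For the popular triples, we set aside the coordinates that occur often. Let
\[ H=\{i\in[K]:\Pr_{a\sim p}[i\in a]\ge\beta\},\qquad\text{so that}\qquad|H|\le L/\beta=J . \]
For a codeword $a$, let $\mathcal T(a)=\{I\setminus H:I\subseteq a,\ h(I)\text{ is popular}\}$. The next claim says that, outside $H$, a typical codeword has few popular splittings.

\begin{claim}\label{clm:traces}
$\sum_ap(a)\,|\mathcal T(a)|\le2^j$.
\end{claim}
\begin{proof}
Call a codeword $a$ in the support of $p$ \emph{rich} if $\mathcal T(a)$ contains $j$ linearly independent vectors. We have $|\mathcal T(a)|\le2^{j-1}$ if $a$ is not rich, and $|\mathcal T(a)|\le2^L$ always. So it suffices to show that rich codewords have probability at most $2^{-L}$.

Suppose not. For each rich $a$, choose subsets $I_1(a),\ldots,I_j(a)$ of $a$ with popular syndromes whose parts outside $H$ are linearly independent. There are at most $8^{Lj}$ possible sequences of syndromes. Hence some family $\mathcal B$ of rich codewords shares one sequence and has $p(\mathcal B)>2^{-L}8^{-Lj}=L\beta$.

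Fix $a\in\mathcal B$. A sample from $p$ meets $a\setminus H$ with probability at most $L\beta$, so some $a'\in\mathcal B$ is disjoint from $a\setminus H$. The $j$ vectors $I_l(a)+I_l(a')$ have syndrome zero, so they lie in $C$. They are linearly independent, because their restrictions to $a\setminus H$ are. Their supports lie in $a\cup a'$, which has size at most $2L$. Since $2L\le J$ and $2L<tj$, this contradicts \Cref{def:code}.
\end{proof}

\begin{claim}\label{clm:popular}
Triples whose syndrome is popular contribute at most $M_0^3\,2^{3j/2}$.
\end{claim}
\begin{proof}
For disjoint $Y,Y'\subseteq[K]\setminus H$, let $F_{Y,Y'}$ be the restriction of $F$ to codewords $a$ with $a\setminus H=Y\cup Y'$ and $Y\in\mathcal T(a)$. Put $N(Y,Y')=\|F_{Y,Y'}\|_2$, and put $N(Y,Y')=0$ for pairs that are not disjoint. By \Cref{clm:traces}, the squared Frobenius norm of $N$ is at most $2^j$.

Group the triples with popular syndrome by the sets $Y_i=I_i\setminus H$. One group contributes at most
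\[ \sum_{a_1+a_2+a_3=0}F_{Y_2,Y_3}(a_1)\,F_{Y_3,Y_1}(a_2)\,F_{Y_1,Y_2}(a_3)=\E[g_1g_2g_3], \]
where $g_1,g_2,g_3:V\to\R$ have these three restrictions as their Fourier transforms. \Cref{lem:few} applies to each $g_i$. By H\"older's inequality,
\[ \E[g_1g_2g_3]\le\|g_1\|_4\|g_2\|_4\|g_3\|_4\le M_0^3\,N(Y_2,Y_3)\,N(Y_3,Y_1)\,N(Y_1,Y_2). \]
Summing over all groups gives $M_0^3\operatorname{Tr}(N^3)\le M_0^3\,2^{3j/2}$.
\end{proof}

Claims~\ref{clm:unpopular} and~\ref{clm:popular} prove \Cref{thm:triangles} with $M=27\,(1+M_0^3\,2^{3j/2})$, which depends only on $\Gamma$.

\section{Proof of \Cref{thm:main}}\label{sec:kcut}

We follow the idea of Manurangsi's reduction~\cite{Man17}. Isolating the vertices of a set that keeps its edges costs about half of their total degree. Separating an expanding set costs all of it.

Choose $\eta\in(0,1)$ with $2(1-\eta)^2/(1+\eta)>2-\gamma$, and choose $d_0\ge2$ with $2d_0$ at least the desired degree. Fix the graph $A$ and the parameters of \Cref{lem:sound,lem:complete}.

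\paragraph{The simple graph.}
Let $G$ have vertex set $\Omega\times[\tau]$, and put $n=|\Omega|\tau$ and $k=\de n+1$. From now on, asymptotic notation refers to $\tau\to\infty$ with $A$ fixed. Join distinct vertices $(u,i)$ and $(v,j)$ independently with probability $A(u,v)$.

For $X\subseteq V(G)$, let $f_X(v)$ be the fraction of the $\tau$ copies of $v$ that lie in $X$. Let $e(X,Y)$ count ordered adjacent pairs in $X\times Y$. By Hoeffding's inequality and a union bound over $4^n$ pairs of sets, we can fix $G$ so that
\begin{equation}\label{eq:sample}
e(X,Y)=n\tau\,\langle f_X,Af_Y\rangle\pm O(n^{3/2})\qquad\text{for all }X,Y.
\end{equation}
The error term is $o(n\tau)$.

\paragraph{The relaxation.}
Given $x$, let $x'$ be as in \Cref{lem:complete}. Make $(v,j)$ a singleton part whenever $x'_v=1$, and put all other vertices in part $k$. To name the singleton parts, reserve $\de m$ names from $[k-1]$ for each block and each $j\in[\tau]$, and assign them to the chosen vertices of the block in a fixed order.

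Each variable $y_{w,i}$ of \eqref{eq:program} is then a Boolean function of one block of $x$. For every $x$, each vertex lies in exactly one part, each of the first $k-1$ parts has size $1$, and the last has size $n-k+1$. By \Cref{fact:sub}, we obtain a feasible pseudo-expectation of degree $2d_0$.

An edge between copies of $u$ and $v$ is cut exactly when $x'_v+x'_u(1-x'_v)=1$. The pseudo-expectation of this expression lies in $[0,1]$ by \Cref{fact:local}. Apply \eqref{eq:sample} to the sets of copies of each pair $u,v$. The value of the relaxation is at most
\[ \frac{n\tau}2\,\pE[\mu(x')+\cut(x')]+o(n\tau)\le\Big(\frac{(1+\eta)\de}2+o(1)\Big)n\tau . \]

\paragraph{The optimum.}
Take any partition of $V(G)$ into $k$ nonempty parts. Add parts to a set $X$ in order of increasing size, and stop as soon as $|X|\ge(1-\eta)\de n$. This uses at most $\lceil(1-\eta)\de n\rceil$ parts. At least $\eta\de n$ parts remain, and each is at least as large as the last part added. That part therefore has at most $1/(\eta\de)$ vertices, so $|X|\le\de n$ for large $\tau$.

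Every edge leaving $X$ is cut by the partition. By \eqref{eq:sample} and \Cref{lem:sound}, the number of such edges is at least
\[ n\tau\big(\mu(f_X)-\langle f_X,Af_X\rangle-o(1)\big)\ge\big((1-\eta)^2\de-o(1)\big)n\tau . \]
For large $\tau$, this is positive and is at least $2-\gamma$ times the value of the relaxation. \qed

\end{document}
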